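# The sharp regularity threshold for the cubic Schrödinger equation on the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic Schrödinger equation on the unit disc, with Dirichlet boundary condition and no symmetry assumption, is locally well-posed in $H^s$ for $s>1/3$. This is optimal up to the endpoint. It closes the gap between the known well-posedness above $2/3$ and the instability below $1/3$ found by Burq, Gérard and Tzvetkov. The proof rests on sharp $L^4$ and bilinear Strichartz estimates. We also obtain global solutions below the energy space for nonradial data.

## 1. Introduction

Let $\mathbb D$ be the unit disc, $\Delta$ its Dirichlet Laplacian, and $H^s$ the domain of $(-\Delta)^{s/2}$. For dyadic $N$, let $P_N$ project onto $\sqrt{-\Delta}\in[N,2N)$. We study
$$i\partial_tu+\Delta u=\pm|u|^2u,\qquad u(0)=u_0\in H^s. \tag{NLS}$$

### Previous results

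Brezis and Gallouët [BG] constructed global $H^2$ solutions of the defocusing equation. After work of Anton [An], Blair, Smith and Sogge [BSS] proved an $L^4$ Strichartz estimate with loss of $1/3$ of a derivative on surfaces with boundary. Jiang [Ji] proved a bilinear estimate with loss $2/3+\varepsilon$, and local well-posedness for $s>2/3$. To my knowledge this is the best range stated in the literature for general data on the disc. In the other direction, Burq, Gérard and Tzvetkov [BGT1] used whispering gallery modes to show that uniform continuity of the flow on the disc breaks down below $s=1/3$.

On closed surfaces, summing semiclassical estimates gives $s>1/2$ [BGT2]. The three-dimensional analogue of this bound has been reached on domains [Pl, Iv]. Sharp thresholds below $1/2$ are known on flat tori [Bo, BD] and on the sphere [BGT3], where the spectrum has arithmetic structure. Related $L^4$ bounds for thin spectral projectors on the disc are in [Ch].

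Radial data exclude whispering gallery modes, and more is known for them [Tz]. Sy and Yu [SY] treated radial data for $(-\Delta)^\alpha$, $2/3<\alpha\le1$. For defocusing (NLS) their theorem gives global well-posedness for radial data and $s>(2+\sqrt2)/4\approx0.854$.

### New results

**Theorem 1.** For every $\varepsilon>0$ and all dyadic $N$ and $N_1\ge N_2$,
$$\|e^{it\Delta}P_Nf\|_{L^4([0,1]\times\mathbb D)}\lesssim_\varepsilon N^{1/6+\varepsilon}\|f\|_2, \tag{1.1}$$
$$\|e^{it\Delta}P_{N_1}f\cdot e^{it\Delta}P_{N_2}g\|_{L^2([0,1]\times\mathbb D)}\lesssim_\varepsilon N_2^{1/3+\varepsilon}\|f\|_2\|g\|_2. \tag{1.2}$$
The exponents $1/6$ and $1/3$ cannot be lowered.

Write $\|u\|_{X^{s,\gamma}}=\|e^{-it\Delta}u\|_{H^\gamma_tH^s}$.

**Theorem 2.** Let $1/3<s<1$. There is $\gamma>1/2$ with the following property. For each ball of $H^s$ there is $T>0$ such that, for data in that ball, (NLS) has a unique solution in $X^{s,\gamma}[-T,T]\subset C([-T,T];H^s)$. The solution map is Lipschitz and real analytic. For $s<1/3$ the solution map is not $C^3$ at the origin of $H^s$.

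**Theorem 3.** For $7/9<s<1$, the defocusing equation is globally well-posed in $H^s$, and $\|u(t)\|_{H^s}\lesssim_{u_0,\varepsilon}(1+|t|)^{\frac{3(1-s)}{9s-7}+\varepsilon}$.

Larger $s$ are covered by earlier work. We do not treat the endpoint $s=1/3$ or fractional dispersion.

The proof uses decoupling twice. The radial phase of an eigenfunction is a strictly concave function of angular momentum and energy. Elliptic decoupling therefore reduces matters to small blocks of the spectrum. The eigenvalues, as a function of the two quantum numbers, lie on a saddle surface, and we apply hyperbolic decoupling within each block. A bound on circles (Proposition 9) then removes the dependence on $N_1$ in (1.2).

**Notation.** For a finite exponential sum $F$ on $\mathbb R^d$, let $\|F\|_*^4$ be the mean value of $|F|^4$. This norm is invariant under invertible affine changes of variables. Bounded frequencies are handled by $\|P_Nf\|_\infty\lesssim N\|f\|_2$, so in Sections 2–6 we take $N$ large.

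## 2. Eigenfunctions and eigenvalues

The normalized eigenfunctions are $e_n=\varphi_n(r)e^{im\theta}$, with $n=(m,k)$ and eigenvalue $j_n^2$. Here $j_n$ is the $k$th positive zero of $J_{|m|}$, and $\varphi_n$ is a multiple of $J_{|m|}(j_nr)$. Splitting by the sign of $m$ and reflecting $\theta$, we may take $m\ge0$ in all linear estimates.

Put $b_n=m/j_n=\cos\beta_n$. For dyadic $\ell\le1$ define the sector
$$\mathcal S_{N,\ell}=\{n:\ N\le j_n<2N,\ \ell/2<\sin\beta_n\le\ell\}.$$
Since $j_{m,1}-m\sim m^{1/3}$ for $m\geq 1$, a nonempty sector has $\ell\gtrsim N^{-1/3}$.

We use the classical bounds ([Wa, §§8.5, 8.7, 13.74], [La])
$$J_m(x)^2\lesssim\min\big(1,\ x^{-2/3},\ |x^2-m^2|^{-1/2}\big), \tag{2.1}$$
$$|J_m(x)|\le\exp\big(-c(m-x)^{3/2}m^{-1/2}\big)\qquad(0<x<m). \tag{2.2}$$

For real $\nu$, write $J_\nu(x)+iY_\nu(x)=\mathcal Me^{i\vartheta}$, where $\vartheta-x+\nu\pi/2\to-\pi/4$ as $x\to\infty$. The phase $\vartheta$ increases with $x$. The equation $\vartheta(\nu,j)=(\kappa-\frac12)\pi$ defines a smooth function $j(\nu,\kappa)$ with $j(m,k)=j_n$. Set
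$$V(\nu,x)=2x\int_0^\infty K_0(2x\sinh t)e^{-2\nu t}\,dt,\qquad U(\nu,x)=V(\nu,x)+V(-\nu,x).$$
The Wronskian identity and the formulas of Nicholson and Watson [Wa, §§13.73, 15.6] give
$$\mathcal M^2=\frac{2U}{\pi^2x},\qquad \vartheta_x=\frac\pi U,\qquad\partial_\nu j=V(\nu,j),\qquad\partial_\kappa j=U(\nu,j). \tag{2.3}$$

**Lemma 4.** Let $x\ge1$ and $b=\nu/x=\cos\beta\in[-\frac12,1)$. Then
$$V=\frac\beta{\sin\beta}+E_1,\qquad U=\frac\pi{\sin\beta}+E_2,$$
where $E_1,E_2\le0$ and, in the variables $(b,x)$,
$$|\partial_b^p(x\partial_x)^qE_1|\lesssim x^{-2},\qquad|\partial_b^p(x\partial_x)^qE_2|\lesssim x^{-2}(\sin\beta)^{-7-2p}.$$

*Proof.* We have $V=\int_0^\infty K_0(u+g)e^{-bu}du$, with $g=2x\sinh(u/2x)-u\ge0$. Also $\int_0^\infty K_0(u)e^{-bu}du=\beta/\sin\beta$. This identifies the main terms, and the signs follow because $K_0$ decreases.

The power series of $\sinh$ gives $|(x\partial_x)^qg|\lesssim g(1+g)^q$ and $\min(g,1)\lesssim u^3/x^2$. For $i\ge1$ we have $|K_0^{(i)}(v)|\lesssim(1+1/v)^i(1+v)^{-1/2}e^{-v}$. The chain rule therefore yields
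$$\big|(x\partial_x)^q\big(K_0(u+g)-K_0(u)\big)\big|\lesssim x^{-2}u^2(1+u)^{1/2}e^{-u}.$$
Integrate against $u^pe^{\mp bu}$ and use $1-b\sim\sin^2\beta$. ∎

By (2.3), $\int_0^1J_m(j_nr)^2r\,dr=\frac12J_m'(j_n)^2=1/(j_nU)$. Hence on $\mathcal S_{N,\ell}$,
$$\varphi_n(r)^2\lesssim N\ell^{-1}J_m(j_nr)^2. \tag{2.4}$$

For $x>m$ let $S(m,x)=x(\sin\beta-\beta\cos\beta)\sim x\sin^3\beta$. Then $S_x=\sin\beta$ and $S_m=-\beta$. When $S$ exceeds a large constant, Lemma 4 gives
$$|\vartheta_x-S_x|\lesssim S_x/S^2. \tag{2.5}$$
Integrate from $x=\infty$, and use monotonicity of $\vartheta$ where $S$ is bounded. This gives
$$\pi k=S(m,j_n)+O(1). \tag{2.6}$$

The next lemma describes the saddle. Use coordinates $z=(\nu,\ell^{-2}\kappa)$, and put $H(z)=j^2$ and $K=N\ell^3$.

**Lemma 5.** Suppose $K\ge C_0$, a large constant. Consider the region $j\sim N$, $\sin\beta\sim\ell$, $b\ge-1/2$. Let a prime denote differentiation along a constant vector $v$ in the $z$-plane, and put $p=j'$, $q=j\beta'$. Then
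$$|p|+|q|\sim|v|,\qquad |q|\lesssim\ell|v_1|+|v_2|,\qquad|\partial^\alpha H|\lesssim(N\ell)^{2-|\alpha|}\quad(|\alpha|\ge2),$$
$$H''=2(p^2-q^2)+O\Big(\frac{|v|^2}{K^2}\Big),\qquad H'''=\frac{8q^3\cot\beta}{j}+O\Big(\frac{|v|^3}{K^2N\ell}\Big). \tag{2.7}$$

*Proof.* Take $|v|=1$. Let $\mathcal A$ be the class of functions that remain uniformly bounded under repeated application of $j\partial_j$ and $\ell^2\partial_b$. By Lemma 4, the functions $V$, $\ell U$ and $\ell^{-2}(bV-1)$ belong to $\mathcal A$, and $\ell U\sim1$.

Differentiating $\nu=j\cos\beta$ gives
$$v_1=p\cos\beta-q\sin\beta. \tag{2.8}$$
Thus
$$p=Vv_1+\ell^2Uv_2,\qquad q=\frac{(bV-1)v_1+b\ell^2Uv_2}{\sin\beta}.$$
This linear map has coefficients in $\mathcal A$ and determinant $\ell^2U/\sin\beta\sim1$. The first two claims follow. Moreover, differentiation along $v$ equals $p\partial_j-j^{-1}q\sin\beta\,\partial_b$, so it maps $\mathcal A$ into $(N\ell)^{-1}\mathcal A$.

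By Lemma 4, $p=(\beta v_1+\pi\ell^2v_2)/\sin\beta$ modulo $\ell K^{-2}\mathcal A$. Differentiating and using (2.8), we obtain $jp'=-q^2+e$ with $e\in K^{-2}\mathcal A$. Hence $H''=2(p^2-q^2+e)\in\mathcal A$, which also gives the higher derivative bounds. Differentiating (2.8) gives $jq'=-pq+(e-2q^2)\cot\beta$. Substitute these into $H'''=4pp'-4qq'+2e'$. ∎

## 3. Two decoupling lemmas

Call a convex set *$\delta$-flat* for $\phi$ if $|\phi(\xi')-\phi(\xi)-\nabla\phi(\xi)\cdot(\xi'-\xi)|\le\delta$ on it. Let
$$\phi(\xi)=\xi_1\xi_2+\sum_{3\le|\alpha|\le d}c_\alpha\xi^\alpha,\qquad|c_\alpha|\le10^{-10d}. \tag{3.1}$$

We use the following theorem of Guth, Maldague and Oh [GMO, Theorem 2.2 and §2.1]. For $0<\delta<1/2$ there is a family of $O(\delta)$-flat rectangles $T$, of area $\sim\delta$ and with overlap $O(\log\frac1\delta)$, such that
$$\|f\|_{L^4(\mathbb R^3)}^2\lesssim\delta^{-\varepsilon}\sum_T\|f_T\|_{L^4(\mathbb R^3)}^2$$
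whenever $\hat f$ is supported in the $\delta$-neighbourhood of the graph of $\phi$ over $[0,1]^2$. Here $f_T$ is defined by a smooth multiplier in $\xi$, bounded by $1$ and supported in $2T$. All constants depend only on $d$ and $\varepsilon$.

**Lemma 6.** Let $\xi_n\in[0,1]^2$ be finitely many distinct points, and let $\tau_n=\phi(\xi_n)+O(\delta)$. Suppose that every $O(\delta)$-flat convex set of area $O(\delta)$ contains at most $\mathcal N$ of these points. Then
$$\delta\int_{|t|\lesssim1/\delta}\Big\|\sum a_ne^{i(x\cdot\xi_n+t\tau_n)}\Big\|_*^4dt\lesssim\delta^{-\varepsilon}\mathcal N\|a\|_{2}^4,$$
where the mean is taken in $x$.

*Proof.* We first check that the sets $2T$ have small overlap. By equivalence of norms on polynomials, $2T$ is $O(\delta)$-flat, and $|\nabla^2\phi(\xi)(v,v')|\lesssim\delta$ for $\xi\in2T$ and $v,v'\in T-T$. Fix $\xi\in[0,1]^2$ and use null coordinates for $\nabla^2\phi(\xi)$. Every $T$ with $\xi\in2T$ then lies in one of $O(\log\frac1\delta)$ dyadic boxes centred at $\xi$, each of area $O(\delta)$. Comparing areas shows that there are $O(\log^2\frac1\delta)$ such $T$.

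Multiply the sum by $\chi(\delta t)\chi(x_1/R)\chi(x_2/R)$, where $\chi$ is Schwartz with compact Fourier support. Apply the theorem and let $R\to\infty$. Cauchy–Schwarz gives $\|\sum c_ne^{ix\cdot\xi_n}\|_*^4\le\mathcal N\|c\|_2^4$ for a sum of at most $\mathcal N$ terms. Summing over $T$ completes the proof. ∎

The second lemma is a variable-coefficient form of elliptic decoupling. Its proof is the iteration of Pramanik and Seeger, as used in [BD, §7] and [BHS].

**Lemma 7.** Let $Q$ be a square of side $\sim1$. Let $\Phi(y,\xi)$ be real on $[0,1]\times2Q$, with bounded derivatives and with $\partial_y\nabla_\xi^2\Phi$ uniformly definite. If $f$ is a finite exponential sum with frequencies in $Q$, and $M\ge1$, then
$$\int_0^1\|e^{iM\Phi(y,D)}f\|_*^4\,dy\lesssim_\varepsilon M^\varepsilon\Big(\sum_\tau\|f_\tau\|_*^2\Big)^2.$$
Here $D=-i\nabla_x$, the squares $\tau$ of side $\sim M^{-1/2}$ partition $Q$, and $f_\tau$ is the part of $f$ with frequencies in $\tau$.

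*Proof.* We use two facts.

(a) Suppose the derivatives of a real function $\psi$ of orders at least two are $O(\nu^{-2})$ on the double of a square of side $\nu\lesssim1$. Then $e^{i\psi(D)}$ preserves $\|\cdot\|_*$, up to constants, on sums with frequencies in that square. Indeed, the affine part of $\psi$ acts by a translation and a phase. The rest, and its inverse, act by convolution with kernels bounded in $L^1$.

(b) If $\psi$ has bounded derivatives and uniformly definite Hessian, then
$$\frac1Y\int_0^Y\|e^{iy\psi(D)}f\|_*^4dy\lesssim Y^\varepsilon\Big(\sum_{\operatorname{side}\tau\sim Y^{-1/2}}\|f_\tau\|_*^2\Big)^2.$$
This is the $L^4$ decoupling theorem of Bourgain and Demeter [BD], applied with cutoffs as in Lemma 6. The resulting Schwartz tails in $y$ are harmless, because the argument for (a) gives $\|e^{iy\psi(D)}f_\tau\|_*\lesssim(1+|y|/Y)^C\|f_\tau\|_*$.

Write $T_y=e^{iM\Phi(y,D)}$. Suppose the frequencies of $f$ lie in a square of side $\nu$, with $\Gamma=M\nu^2\ge1$. On an interval of length $\Gamma^{-1/2}$ starting at $y_0$, fact (a) lets us replace $\Phi$ by $\Phi(y_0,\xi)+(y-y_0)\Phi_y(y_0,\xi)$. Then (b), with $Y=M\Gamma^{-1/2}$, decouples $f$ into squares $\tau$ of side $\nu\Gamma^{-1/4}$. On these squares (a) gives $\|T_{y_0}f_\tau\|_*\sim\|T_yf_\tau\|_*$ throughout the interval. Summing over intervals and using Minkowski's inequality,
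$$\Big(\int_0^1\|T_yf\|_*^4dy\Big)^{1/2}\lesssim M^{\varepsilon'}\sum_\tau\Big(\int_0^1\|T_yf_\tau\|_*^4dy\Big)^{1/2}.$$
This step replaces $\Gamma$ by $\Gamma^{1/2}$. After $O_\varepsilon(1)$ steps we have $\Gamma\le M^{\varepsilon/10}$. Finish with the triangle inequality and (a), choosing $\varepsilon'$ small. ∎

## 4. Exponential sums over the spectrum

Put $\lambda_n=\lfloor j_n^2\rfloor$. For a finite set $B$ of indices, let $\Lambda(B)$ be the best constant in
$$\Big\|\sum_{n\in B}a_ne^{i(m\theta-\lambda_nt)}\Big\|_*^4\le\Lambda(B)\|a\|_2^4,$$
where the mean is taken over $(t,\theta)\in\mathbb T^2$.

**Proposition 8.** Let $B\subset\mathcal S_{N,\ell}$. Suppose that on $B$ the quantity $j_n$ varies by at most $X$, the quantity $b_n$ varies by at most $Y$, and $b_n\ge b_*\ge0$. Put
$$L_0=(N/\ell)^{1/2},\qquad W=NY/\ell,\qquad X_0=\max(L_0,W),\qquad E=\min\big(X,W,(N/b_*)^{1/3}\big).$$
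Then
$$\Lambda(B)\lesssim_\varepsilon(2+X+W)^\varepsilon\Big(1+\frac X{X_0}\Big)\Big(\frac{X_0}{L_0}\Big)^2(1+\ell^2E).$$

*Proof.* The bound increases with $X$ and $Y$, so we may assume $X\le N$ and $Y\lesssim\ell^2$.

**Step 0: bounded $K$.** If $K=N\ell^3\le C_0$, then $k=O(1)$ by (2.6). Fix $k$. Both $j$ and $b$ increase with $\nu$, since $0<V$ and $bV<1$. Thus the values of $(j,b)$ between two indices of $B$ stay in the range of the sector. There Lemma 4 gives
$$\partial_\nu^2(j^2)=2V^2+2(1-bV)\partial_bV+2Vj\partial_jV=2+O(\ell^2).$$
By uniform convexity, $m_1+m_2$ and $\lambda_{n_1}+\lambda_{n_2}$ determine $O(1)$ pairs. Hence $\Lambda(B)\lesssim1$. From now on assume $K\ge C_0$.

**Step 1: shortening the energy range.** Split $B$ into $O(1+X/X_0)$ parts according to intervals of length $NX_0$ for $\lambda_n$. Let $x_i$ be the $\|\cdot\|_*$ norms of the corresponding sums. Only quadruples of parts with $i_1+i_2-i_3-i_4=O(1)$ contribute to the fourth moment. That moment is therefore at most a constant times
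$$\|x*x\|_2^2\le\|x\|_1^2\|x\|_2^2\lesssim(1+X/X_0)\|x\|_2^4.$$
So we may assume $X\lesssim X_0$.

**Step 2: adding the second quantum number.** Fix $n_0\in B$. The function $S/j$ depends only on $b$, and its second derivative is $1/\sin\beta$. Hence (2.6) gives
$$\pi k=j_n\sin\beta_{n_0}-m\beta_{n_0}+O(1+NY^2/\ell).$$
Also $j_n$ is an affine function of $\lambda_n$ up to $O(X_0^2/N)$. Thus $k$ is an affine function of $(m,\lambda_n)$ up to $O(X_0^2/L_0^2)$.

Consequently, every quadruple contributing to the fourth moment has $|k_1+k_2-k_3-k_4|\lesssim X_0^2/L_0^2$. The contribution of each value of this integer is a Fourier coefficient of $|F|^4$, where
$$F(t,\theta,y)=\sum_{n\in B}a_ne^{i(m\theta+ky-\lambda_nt)}.$$
With $Z=2+X+W$, it therefore suffices to prove
$$\|F\|_*^4\lesssim Z^{C\varepsilon}(1+\ell^2E)\|a\|_2^4. \tag{4.1}$$

**Step 3: hyperbolic decoupling.** By Lemma 5, the points $z_n=(m,\ell^{-2}k)$ form a set of diameter $\lesssim X+W\lesssim\min(Z,N\ell)$. If $Z$ is bounded, so is their number. Otherwise split them into $O(Z^{2\varepsilon})$ sets of diameter at most $Z_1=Z^{-\varepsilon}\min(Z,N\ell)$.

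On each set, approximate $H$ by its Taylor polynomial of degree $d=d(\varepsilon)$. In coordinates rescaled by $Z_1$, the error has $C^3$ norm $O(Z^{2-\varepsilon(d-1)})=O(1)$. By (2.7), the Hessian of $H$ is bounded, indefinite and uniformly nondegenerate.

Subtract the affine part, divide by $Z_1^2$, and change coordinates affinely, splitting into $O(1)$ further pieces if necessary. The polynomial becomes $\pm\phi$, with $\phi$ as in (3.1) and $c_\alpha=O(Z^{-\varepsilon})$. Removing the affine part only translates the spatial variables and changes a phase. Thus Lemma 6 applies with $\delta\sim Z_1^{-2}$.

It remains to count the points $z_n$ in a convex set of area $O(1)$ that is $O(1)$-flat for the Taylor polynomial. The lattice $\mathbb Z\times\ell^{-2}\mathbb Z$ has covolume at least $1$. So there are $O(1)$ such points unless they are collinear.

In the collinear case let $v$ join the two extreme points. We may assume $|v|$ is large. Flatness and equivalence of norms on polynomials give $|H''|+|H'''|\lesssim1$ along the segment.

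The formula for $H''$ forces $|p|\sim|q|\sim|v|$ along the whole segment. In particular $p$ and $q$ do not change sign. Integrating them gives $|v|\lesssim X$ and $|v|\lesssim W$.

The formula for $H'''$, evaluated at an endpoint, gives $b_*|v|^3\lesssim N$. Indeed, if $b\ge1/2$ there, the error term is absorbed because $K\ge C_0$. If $b<1/2$, then $K=N$ and the error term is $O(1)$. Hence $|v|\lesssim E$.

If $v_2\ne0$, the segment contains at most $1+\ell^2|v|$ lattice points. If $v_2=0$, then $|v|\sim|q|\lesssim\ell|v|$. So $\ell\sim1$, and the same bound holds up to a constant. This proves (4.1). ∎

## 5. Localization in the radial variable

Expand $e^{-it(j_n^2-\lambda_n)}$ in its power series. This reduces (1.1) and (1.2) to the same estimates for the time-periodic functions
$$u(r)=\sum_na_n\varphi_n(r)e^{i(m\theta-\lambda_nt)}.$$
Fix a small $\eta>0$. We write $A\lessapprox B$ for $A\le C_\eta N^{C\eta}B$, with $C$ absolute. In this section $a$ is supported in one sector $\mathcal S_{N,\ell}$. There are $O(\log N)$ nonempty sectors.

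### Cells

Let $M_0\sim N^\eta$ be dyadic. Divide $0\le r<1$ into dyadic shells $[\varrho/2,\varrho)$ and a central interval $[0,\varrho)$ with $\varrho=M_0/N$. For each $\varrho$, let $h_0$ be the largest dyadic number not exceeding $\varrho(M_0/N\varrho)^{2/3}$.

For $r$ in a given shell or in the central interval, make a Whitney decomposition of the pairs $(r,b)$ relative to the diagonal, stopping at scale $h_0$. This produces:

- *turning cells* $R\times I$, where $R,I$ are equal or adjacent dyadic intervals of length $h=h_0$;
- *oscillatory cells* $R\times I$, of side $h\ge h_0$, on which $r-b\sim h$;
- a remainder on which $b\ge r+h_0$.

On the remainder, (2.2) and (2.4) give $|\varphi_n(r)|\lesssim Ne^{-cM_0}$, so we discard it. There are $O(\log^2N)$ pairs $(\varrho,h)$. For each pair, every $R$ is matched with $O(1)$ intervals $I$, and conversely.

For a cell define
$$\sigma=(h/\varrho)^{1/2}\le1,\qquad M=N\varrho\sigma^3,\qquad L=N\sigma M^{-1/2}=(N/\varrho\sigma)^{1/2}.$$
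We have $M\gtrsim M_0$, and $M\sim M_0$ on turning cells. On every cell $b\lesssim\varrho$ and $|r^2-b^2|\lesssim\varrho^2\sigma^2$. On oscillatory cells $r^2-b^2\sim\varrho^2\sigma^2$. If $n\in\mathcal S_{N,\ell}$ and $(r,b_n)$ lies in the cell, then
$$\sigma\gtrsim N^{-1/3},\qquad N^{-1}\lesssim\varrho\sigma\lessapprox\ell,\qquad\varphi_n(r)^2\lessapprox(\ell\varrho\sigma)^{-1}. \tag{5.1}$$
For oscillatory cells, the upper bounds follow from $r^2-b_n^2\le\ell^2$, (2.4) and the last bound in (2.1). For turning cells, use $\varrho\sigma\lessapprox\varrho^{2/3}N^{-1/3}$ and $J_m(j_nr)^2\lessapprox(N\varrho)^{-2/3}$.

### Groups

Let $r_0\sim\varrho$ be the right endpoint of $R$. For $b_n\in I$,
$$\lambda_n=(m/r_0)^2+O(N^2\sigma^2).$$
Divide these indices into *groups* according to intervals of length $N\sigma$ for $m/r_0$. Within a group, $j_n$ varies by $O(N\sigma)$.

If a quadruple contributes to a fourth moment in $(t,\theta)$, then $m_1+m_2=m_3+m_4$ and $|(m_1-m_3)(m_1-m_4)|\lesssim(r_0N\sigma)^2$. Its indices therefore form two pairs, each lying in groups a bounded distance apart. This is the usual Córdoba–Fefferman orthogonality. By Hölder's inequality, any sum $F=\sum_{b_n\in I}c_ne^{i(m\theta-\lambda_nt)}$ satisfies
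$$\|F\|_*^2\lesssim\sum_{\text{groups }B}\|F_B\|_*^2. \tag{5.2}$$

**Proposition 9 (restriction to circles).** For $0\le r<1$,
$$\|u(r)\|_*^4\lessapprox N^{4/3}(r+N^{-1})^{-2}\|a\|_2^4.$$

*Proof.* The point $r$ meets $O(\log N)$ cells, and $\varrho\gtrsim r+N^{-1}$. By (5.1) and (5.2), it suffices to show $(\ell\sigma)^{-2}\Lambda(B)\lessapprox N^{4/3}$ for every group $B$.

At a logarithmic cost, assume either $b_n\sim b_0\ge N^{-1/2}$ on $B$, or $b_n\le b_0=N^{-1/2}$ on $B$. Apply Proposition 8 with $X\sim N\sigma$ and $Y\sim\min(h,b_0)$. In both cases
$$E\lesssim\min\big(W,(N/Y)^{1/3}\big).$$
In the second case this holds because $\ell=1$ and $W\lesssim N^{1/2}\lesssim(N/Y)^{1/3}$.

By (5.1), $L_0+W\lessapprox N\sigma$. Hence
$$(\ell\sigma)^{-2}\Lambda(B)\lessapprox(\ell\sigma)^{-1}(L_0+W)(1+\ell^2E).$$
We use $\ell,\sigma\gtrsim N^{-1/3}$, $Y\lesssim\sigma^2$, and $E\lesssim W^{1/4}(N/Y)^{1/4}=N^{1/2}\ell^{-1/4}$. The four terms satisfy
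$$\frac{L_0}{\ell\sigma}=\frac{N^{1/2}}{\ell^{3/2}\sigma},\qquad\frac W{\ell\sigma}\lessapprox\frac N\ell,\qquad\frac{\ell L_0E}\sigma\lesssim\frac N\sigma,\qquad\frac{\ell WE}\sigma\lesssim\frac{N^{4/3}Y^{2/3}}\sigma.$$
Each is $\lessapprox N^{4/3}$. ∎

**Proposition 10 (estimate on a cell).** Let $R\times I$ be a cell. Suppose that, on the support of $a$, we have $b_n\in I$ and $j_n$ varies by at most $w$. Then
$$\int_R\|u(r)\|_*^4\,r\,dr\lessapprox\big((Nw)^{1/3}+\sigma^{-2}\big)\|a\|_2^4.$$

*Proof.* Call a subset of the support of $a$ a *block* if on it $j_n$ varies by $\lessapprox L$ and $b_n$ varies by $\lessapprox1/L$. We first prove
$$\int_R\|u(r)\|_*^4\,r\,dr\lessapprox\ell^{-2}\max_{\text{blocks }B}\Lambda(B)\,\|a\|_2^4. \tag{5.3}$$
By (5.2) and Minkowski's inequality, we may work in one group.

**Turning cells.** Here the group is itself a block, because $N\sigma=LM^{1/2}$ and $h=M^{1/2}/L$. So (5.3) follows from (5.1) and $\int_Rr\,dr\lesssim\varrho^2\sigma^2$.

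**Oscillatory cells.** Using $J_m=\mathcal M\cos\vartheta$, write
$$\varphi_n(r)=\sum_\pm A_n^\pm(r)e^{\pm i\Psi_n(r)},\qquad\Psi_n(r)=\int_{r_0}^r\sqrt{\lambda_n-m^2/\tilde r^2}\,d\tilde r.$$
At the point $(m,j_nr)$ we have $\sin\beta\sim\sigma$ and $S\sim M$. Lemma 4 and (2.3) give $|\partial_r\log\mathcal M|\lesssim1/h$. By (2.5),
$$|\partial_r(\vartheta-\Psi_n)|\lesssim N\sigma M^{-2}+(N\sigma)^{-1}\lesssim1/h.$$
Hence $|A_n^\pm|+h|\partial_rA_n^\pm|\lesssim(\ell\varrho\sigma)^{-1/2}$ on $R$. Write $A_n^\pm(r)=A_n^\pm(r_0)+\int_{r_0}^r\partial_rA_n^\pm$ and apply Minkowski's inequality. This reduces (5.3) to amplitudes that are independent of $r$ and of size $O((\ell\varrho\sigma)^{-1/2})$.

Choose $m_0$ in the group and set
$$r=r_0-hy,\qquad\xi_1=\frac{m-m_0}{r_0N\sigma},\qquad\xi_2=\frac{\lambda_n-(2m_0m-m_0^2)/r_0^2}{(N\sigma)^2}.$$
The vector $\xi$ is bounded and is an affine function of $(m,\lambda_n)$. We have $\Psi_n=-M\int_0^y\sqrt{G(\tilde y,\xi)}\,d\tilde y$, where
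$$G=\xi_2-\xi_1^2-g(y)\Big(\frac{m_0}{r_0N}+\sigma\xi_1\Big)^2,\qquad g(y)=\frac{r_0^2/r^2-1}{\sigma^2}\ge0.$$
The function $g$ has bounded derivatives, and $G\sim1$ at our frequencies for all $y\in[0,1]$. Cover these frequencies by $O(1)$ small squares on whose doubles $G\sim1$. There
$$\nabla_\xi^2\sqrt G=-\frac{1+g\sigma^2}{G^{1/2}}\begin{pmatrix}1&0\\0&0\end{pmatrix}-\frac{\nabla G\otimes\nabla G}{4G^{3/2}}.$$
This matrix is uniformly negative definite, since $\partial_{\xi_2}G=1$.

Lemma 7 now decouples the sum into $\xi$-squares of side $M^{-1/2}$. On such a square, $m/r_0$ varies by $O(L)$ and $j_n^2-m^2/r_0^2$ varies by $O(N\sigma L)$. Thus $j_n$ varies by $O(L)$ and $b_n^2$ varies by $O(\varrho^2\sigma L/N)$. If $\sigma$ is small, then $b_n\sim\varrho$, so $b_n$ varies by $O(\varrho\sigma L/N)=O(1/L)$. If $\sigma\sim1$, the same conclusion follows directly from $b_n=m/j_n$. Each square therefore gives a block, and (5.3) follows.

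**The bound for a block.** In Proposition 8 we have $X\lessapprox\min(w,L)$ and, by (5.1), $W\lessapprox L_0^2/L\lessapprox L_0$. Therefore
$$\ell^{-2}\Lambda(B)\lessapprox(1+X/L_0)(\ell^{-2}+E). \tag{5.4}$$
Note that $\min(w,N^{1/2})\le(Nw)^{1/3}$.

If $\ell=1$, then $L_0=N^{1/2}\le L\lesssim N$ and $E\lessapprox\min(w,N/L)$. The right side of (5.4) is
$$\lessapprox1+E+N^{1/2}X/L\lessapprox1+\min(w,N^{1/2}).$$

If $\ell\le1/2$, then $b_n\ge\sqrt3/2$. So $\varrho\sim1$, $L\lesssim N^{2/3}$ and $E\lessapprox\min(w,N^{1/3})$. Moreover,
$$\ell^{-2}(1+X/L_0)\lessapprox\ell^{-3/2}\sigma^{-1/2}\lessapprox\sigma^{-2},$$
$$EX/L_0\lessapprox N^{-1/6}w^{1/3}L^{2/3}\lesssim(Nw)^{1/3}.$$
In both cases (5.3) gives the claim. ∎

## 6. Proof of Theorem 1

Apply Proposition 10 with $w=N$, and use $\sigma^{-2}\lesssim N^{2/3}$. Summing over cells and sectors gives
$$\int_0^1\|u(r)\|_*^4\,r\,dr\lessapprox N^{2/3}\|a\|_2^4. \tag{6.1}$$
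This proves (1.1).

For (1.2), let $u_1,u_2$ be periodic functions as in Section 5, at frequencies $N_1,N_2$. Let $a$ be the coefficients of $u_1$, and normalize those of $u_2$ in $\ell^2$. The $(\theta,t)$-frequencies of $u_2$ lie in a rectangle of size $O(N_2)\times O(N_2^2)$. By orthogonality, we may assume the same of $u_1$. Then, on the support of $a$, $j_n$ varies by at most
$$w\sim N_2^2/N_1.$$
At each radius we bound the mean of $|u_1u_2|^2$ by $\|u_1(r)\|_*^2\|u_2(r)\|_*^2$.

**Case 1: $N_1\le N_2^4$.** Losses $N_1^{C\eta}$ are acceptable. Decompose $u_1$ into sectors and cells, and fix $\ell,\varrho,h$. By (6.1) and Proposition 9, every cell $R\times I$ satisfies
$$\int_R\|u_2(r)\|_*^4\,r\,dr\lessapprox\min\big(N_2^{2/3},\ \sigma^2N_2^{4/3}\big).$$
Let $u_{1,I}$ be the part of $u_1$ with $b_n\in I$, and let $a_I$ be its coefficients. Proposition 10 gives
$$\int_R\|u_{1,I}(r)\|_*^4\,r\,dr\lessapprox\big(N_2^{2/3}+\sigma^{-2}\big)\|a_I\|_2^4.$$
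The product of these two bounds is $\lessapprox N_2^{4/3}\|a_I\|_2^4$. By Cauchy–Schwarz,
$$\int_R\|u_{1,I}(r)\|_*^2\|u_2(r)\|_*^2\,r\,dr\lessapprox N_2^{2/3}\|a_I\|_2^2.$$
Summing over cells proves (1.2) in this case.

**Case 2: $N_1>N_2^4$.** Now we must avoid every loss in $N_1$. On the support of $a$, the quantity $b_n$ varies by $O(N_2/N_1)=O(N_1^{-2/3})$. So the support meets $O(1)$ sectors. Let $B$ be its part in $\mathcal S_{N_1,\ell}$. We claim that $\Lambda(B)\lesssim N_2^\varepsilon$.

If $\ell\ge1/N_2$, this follows from Proposition 8 with $X\lesssim1$ and $W\lesssim N_2^2\le L_0$. If $\ell<1/N_2$, then $S(m,j_n)$ varies by $O(\ell N_2)=O(1)$ on $B$. By (2.6), $k$ takes $O(1)$ values. Since $\partial_\nu j\ge1/2$, each of them allows $O(1)$ values of $m$. Thus $\#B=O(1)$, which proves the claim.

The claim and Proposition 9 give
$$\int_0^1\|u_1(r)\|_*^2\|u_2(r)\|_*^2\,r\,dr\lesssim N_2^{2/3+\varepsilon}\sum_n|a_n|^2\int_0^1\frac{\varphi_n(r)^2}{r+N_2^{-1}}\,r\,dr.$$
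We have $\int_0^\varrho\varphi_n^2\,r\,dr\lesssim\varrho$ uniformly in $n$. For $\varrho\ge1/2$ this follows from normalization. For $\varrho<1/2$ and $\ell\le1/2$, it follows from (2.2). For $\ell=1$, it follows from $\varphi_n^2\lesssim|r^2-b_n^2|^{-1/2}$. The last integral in the display is therefore $O(\log(2N_2))$. This proves (1.2).

**Sharpness.** Take $k=1$ and $m\sim N$. By (2.2) and (2.4), $e_n$ is negligible outside $1-r\le N^{-2/3+\eta}$. Hölder's inequality gives
$$\|e_n\|_4^4\gtrsim N^{2/3-\eta}. \tag{6.2}$$
Taking $f=g=e_n$ shows that neither exponent can be lowered. ∎

## 7. Proof of Theorem 2

We follow the scheme of [Bo, BGT3]. The standard transfer argument extends (1.2) to $X^{0,\gamma}$ for $\gamma>1/2$. Bernstein's inequality gives the bilinear constant $N_2$ on $X^{0,1/4}\subset L^4_tL^2_x$. By interpolation, for each small $\varepsilon>0$ there is $\gamma'\in(\frac12-\varepsilon,\frac12)$ such that, with $\mathcal X=X^{0,\gamma'}$,
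$$\|P_{N_1}u\,P_{N_2}v\|_{L^2_{t,x}}\lesssim\min(N_1,N_2)^{1/3+\varepsilon}\|u\|_{\mathcal X}\|v\|_{\mathcal X}. \tag{7.1}$$

Let $u_i=P_{N_i}u_i$, $0\le i\le3$, have unit $\mathcal X$ norm, with $N_1\ge N_2\ge N_3$. Put
$$Q(u_0,u_1,u_2,u_3)=\iint\bar u_0\,\tilde u_1\tilde u_2\tilde u_3\,dx\,dt,$$
where the tildes indicate that exactly one of the last three factors is conjugated. By (7.1),
$$|Q|\lesssim(N_2N_3)^{1/3+\varepsilon}. \tag{7.2}$$
We also claim that
$$|Q|\lesssim N_0^{-1+4\varepsilon}N_2N_3^{1/3+\varepsilon}\qquad\text{if }N_0\gg N_1. \tag{7.3}$$

In this case the four time frequencies can cancel only if some factor has modulation $|\tau+j_n^2|\gtrsim N_0^2$. Such a factor has $L^q_tL^2_x$ norm $O(N_0^{-1+4\varepsilon})$, where $1/q=1/2-\varepsilon$. Every factor is bounded in $L_t^{1/\varepsilon}L^2_x$.

Apply (7.1) to $u_1u_3$ if the high modulation is on $u_0$ or $u_2$. Apply it to $u_0u_3$ if the high modulation is on $u_1$, and to $u_1u_2$ if it is on $u_3$. Estimate the remaining pair in $L^2_{t,x}$ by Hölder's inequality, using Bernstein's inequality on its lower frequency. Since $N_2^{1/3+\varepsilon}N_3\le N_2N_3^{1/3+\varepsilon}$, this proves (7.3).

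Multiply these bounds by $N_0^s(N_1N_2N_3)^{-s}$, and take $\varepsilon$ small in terms of $s\in(1/3,1)$. The terms with $N_0\lesssim N_1$ sum by (7.2) and Schur's test in $(N_0,N_1)$. The others sum absolutely by (7.3). By duality,
$$\|u\bar vw\|_{X^{s,-\gamma'}}\lesssim\|u\|_{X^{s,\gamma'}}\|v\|_{X^{s,\gamma'}}\|w\|_{X^{s,\gamma'}}.$$
Choose $1/2<\gamma<1-\gamma'$. For $T\le1$, the Duhamel operator maps $X^{s,-\gamma'}[-T,T]$ to $X^{s,\gamma}[-T,T]$ with norm $O(T^{1-\gamma-\gamma'})$; see [BGT3]. The contraction principle gives existence, uniqueness, and Lipschitz and analytic dependence on the data.

Finally, suppose the solution map is $C^3$ at the origin of $H^s$. Then its cubic term satisfies, for a fixed $t>0$,
$$\Big\|\int_0^te^{i(t-t')\Delta}\big(|e_n|^2e^{it'\Delta}e_n\big)dt'\Big\|_{H^s}\lesssim j_n^{3s}.$$
The $e_n$ component shows that the left side is at least $tj_n^s\|e_n\|_4^4$. By (6.2), $s\ge1/3$. ∎

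## 8. Proof of Theorem 3

We use the $I$-method [CKSTT]. By Theorem 2 and approximation, it suffices to bound the global $H^2$ solutions of [BG] in terms of the $H^s$ norm of the data. Constants may depend on this norm.

Let $N$ be large. Let $\mathfrak m$ be the usual smooth nonincreasing symbol, equal to $1$ on $[0,N]$ and to $(N/\xi)^{1-s}$ for $\xi\ge2N$. Set
$$\mathcal I=\mathfrak m(\sqrt{-\Delta}),\qquad A=N^{1-s},\qquad\omega(L)=(1+L/A)\mathfrak m(L),\qquad\delta=A^{-2}N^{-\eta}.$$
Take $\varepsilon\ll\eta\ll1$ in Section 7. We have
$$L\mathfrak m(L)\le A\omega(L),\qquad L/\omega(L)\lesssim\min(L,A+L^{1-s}),\qquad\omega(L)\sim L^s\ \ (L\ge N). \tag{8.1}$$
Let $\mathcal E(u)=\frac12\|\nabla u\|_2^2+\frac14\|u\|_4^4$. Initially $\mathcal E(\mathcal Iu)\lesssim A^2$. As long as this bound persists, conservation of mass gives $\|\omega(\sqrt{-\Delta})u(t)\|_2\lesssim1$.

### Short-time estimates

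Sharp time cutoffs are bounded on $\mathcal X$. Suppose the normalized functions $u_i$ of Section 7 are supported in an interval of length $\delta$. Then $\|u_i\|_{L^p_tL^2_x}\lesssim\delta^{1/p-\varepsilon}$ for $p=4,6$. Bernstein's inequality and (7.1) give
$$|Q|\lesssim c(N_2)c(N_3),\qquad c(L)=\min\big(L^{1/3+\varepsilon},\ \delta^{1/2-2\varepsilon}L\big). \tag{8.2}$$
At fixed time,
$$\Big|\int\bar u_0\tilde u_1\tilde u_2\tilde u_3\,dx\Big|\lesssim\min\Big(1,\frac{N_1}{N_0}\Big)N_2N_3\prod_i\|u_i\|_2. \tag{8.3}$$
The factor $N_1/N_0$ comes from estimating the triple product in $H^1_0$.

Call an interaction *nonresonant* in either of two cases: $N_0\gg N_1$; or $N_2\ll N_1$ and either $N_0\ll N_1$ or $u_1$ is conjugated. Some factor then has modulation $\gtrsim\max(N_0,N_1)^2$. Put that factor in $L^2_tL^2_x$ and the others in $L^6_tL^2_x$. Smooth modulation cutoffs are bounded on these spaces. By (8.3),
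$$|Q|\lesssim\min\Big(1,\frac{N_1}{N_0}\Big)\max(N_0,N_1)^{-1+2\varepsilon}\delta^{1/2-3\varepsilon}N_2N_3. \tag{8.4}$$

Repeat the summation of Section 7 with the weight $\omega(L)$ in place of $L^s$. For $N_0\lesssim N_1$, use (8.2) and $\sum_Lc(L)/\omega(L)\lesssim N^{-\eta/2+C\varepsilon}$; Schur's test loses at most $\log N$. For $N_0\gg N_1$, use (8.4), $\omega(N_0)/\omega(N_1)\lesssim N_0/N_1$, and
$$\frac{N_2N_3}{\omega(N_2)\omega(N_3)}\lesssim A^{1+3\varepsilon}N_0^{1-3\varepsilon}.$$
The trilinear constant is $O(N^{-\eta/2+C\varepsilon})$, which is small. Contraction therefore gives, on an interval of length $\delta$,
$$\sum_L\omega(L)^2\|P_Lu\|_{\mathcal X}^2\lesssim1. \tag{8.5}$$

### The energy increment

Let $F(u)=|u|^2u$ and $\mathcal C=F(\mathcal Iu)-\mathcal IF(u)$. The increment of $\mathcal E(\mathcal Iu)$ over any subinterval is at most
$$\Big|\int\langle\Delta\mathcal Iu,\mathcal C\rangle\,dt\Big|+\int\|\mathcal IF(u)\|_2\|\mathcal C\|_2\,dt. \tag{8.6}$$
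We show that this is $\lessapprox A^3N^{-2/3}$.

For the second term, let $v$ be the part of $u$ at frequencies below $N$. Then
$$\|v\|_2\lesssim1,\qquad\|v\|_\infty+\|\nabla v\|_2\lessapprox A,\qquad\|u-v\|_2\lesssim A/N,\qquad\|u-v\|_6^3\lesssim A^3/N.$$
The last two bounds also hold for $\mathcal Iu-v$. Moreover, $\|(1-\mathcal I)F(v)\|_2\lesssim N^{-1}\|\nabla F(v)\|_2$. Thus $\|\mathcal C\|_2\lessapprox A^3/N$ and $\|\mathcal IF(u)\|_2\lessapprox A^2$. The second term of (8.6) is $\lessapprox A^3/N$.

Decompose the first term dyadically, with $N_0$ the frequency of $\Delta\mathcal Iu$. A piece vanishes unless $\max(N_0,N_1)\gtrsim N$. Write $\mathfrak m_i=\mathfrak m(N_i)$ and $\omega_i=\omega(N_i)$. By (8.5), each piece is bounded by a normalized estimate for $Q$, times square-summable coefficients, times $\Theta/(\omega_2\omega_3)$. Here, by (8.1),
$$\Theta=\frac{N_0^2\mathfrak m_0(\mathfrak m_0+\mathfrak m_1)}{\omega_0\omega_1}\lesssim\begin{cases}A^2(N_0/N_1)^s,&N_0\lesssim N_1,\\ A^2N_0/N_1,&N_0\gg N_1.\end{cases}$$

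*Nonresonant pieces.* Put $N_*=\max(N_0,N_1)\gtrsim N$. By (8.1) and (8.4), each piece is $\lessapprox A\,N_*^{1-2s+2\varepsilon}$. Their sum is $\lessapprox A^3/N$.

*Pieces with $N_0\lesssim N_1$ and $N_2\gtrsim N$.* By (8.2) and Schur's test, their sum is $\lessapprox A^2N^{1/3-s}=A^3N^{-2/3}$.

*Remaining pieces.* Here $N_2\ll N\lesssim N_0\sim N_1$, and $u_1$ is not conjugated. Since $\mathcal I$ is the identity on the two low frequencies, the piece is a commutator of the form
$$Q(v_0,\mathcal Iu_1,u_2,u_3)-Q(\mathcal Iv_0,u_1,u_2,u_3).$$
On frequencies $\sim N_1$, write $\mathcal I=\int\mu(\tau)e^{i\tau\Delta}d\tau$, where $\int|\tau|^a|\mu|\,d\tau\lesssim\mathfrak m_1N_1^{-2a}$ for $0\le a\le1$. With $v=e^{-i\tau\Delta}v_0$, the commutator is the integral against $\mu$ of
$$Q(e^{i\tau\Delta}v,e^{i\tau\Delta}u_1,u_2,u_3)-Q(v,u_1,u_2,u_3).$$

Normalize the four factors in $\mathcal X$. In the first term, replacing $u_2,u_3$ by $e^{i\tau\Delta}u_2,e^{i\tau\Delta}u_3$ costs $O(|\tau|N_2^2c(N_2)c(N_3))$. Next use
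$$\|e^{i\tau\Delta}f-f(\cdot+\tau)\|_{L^2_{t,x}}\lesssim|\tau|^{\gamma'}\|f\|_{\mathcal X}$$
to replace each of the four operators $e^{i\tau\Delta}$ by time translation. By (8.3), this costs $O(|\tau|^{\gamma'}\delta^{1/2-3\varepsilon}N_2N_3)$. The two terms now cancel, because $Q$ is invariant under simultaneous time translation. These pieces therefore sum to
$$\lessapprox A^2\sum_{N_3\le N_2\le N}\frac{(N_2/N)^2c(N_2)c(N_3)+N^{-1}\delta^{1/2}N_2N_3}{\omega_2\omega_3}\lessapprox A^3N^{-2/3}.$$

### Iteration

After $T/\delta$ steps, the total increment is $\lessapprox TA^5N^{-2/3}$. For large $N$ this stays below $A^2$, provided $T\le N^{3s-7/3-C\eta}$. If $s>7/9$, any $T$ can be reached by choosing $N$ large. Then
$$\|u(T)\|_{H^s}\lesssim\|\mathcal Iu(T)\|_{H^1}\lesssim N^{1-s},$$
which is the stated polynomial bound. ∎
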